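\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}
\title{Rational homotopy groups of the space of positive Ricci curvature metrics on a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $k$-th homotopy group of the space of Ricci-positive metrics on $S^n$ contains an element of infinite order whenever $n\geq 11$, $1\leq k\leq n-6$ and $n+k+1$ is divisible by four. These elements are detected by the index difference. They exist already for positive $r$-th intermediate Ricci curvature with $r=\lfloor n/2\rfloor+3$, and they give rise to similar elements on spin manifolds with core metrics.
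\end{abstract}

\maketitle

\section{Introduction}

For a closed manifold $X$ of dimension $n$, let $\R^+(X)$ be the space of metrics of positive scalar curvature (psc-metrics), with the smooth topology. Our subject is the subspace $\R^{\Ric}(X)$ of metrics of positive Ricci curvature. More generally, let $\R_r(X)$ be the space of metrics with $\Ric_r>0$. This means that $\sec(v,w_1)+\dots+\sec(v,w_r)>0$ for all orthonormal vectors $v,w_1,\dots,w_r$. The case $r=1$ is positive sectional curvature, and
\[
\R_1(X)\subset\R_2(X)\subset\dots\subset\R_{n-1}(X)=\R^{\Ric}(X)\subset\R^+(X).
\]

Chernysh \cite{Che} and Walsh \cite{Wal} proved that a surgery preserves the homotopy type of $\R^+(X)$ if both it and its reverse have codimension at least three. Building on this, Botvinnik, Ebert and Randal-Williams \cite{BERW} showed that Hitchin's index difference $\pi_k(\R^+(X))\to KO_{n+k+1}$ is rationally surjective when $X$ is a spin psc-manifold and $n\geq 6$. No such surgery theorem is known for positive Ricci curvature. We show that, for the sphere and in a large range of degrees, the conclusion holds nonetheless. This is Theorem \ref{main} below.

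\medskip
\noindent{\bf Main Theorem.} {\em Let $n\geq 11$ and $1\leq k\leq n-6$, with $n+k+1\equiv 0 \pmod 4$. Let $\lfloor n/2\rfloor+3\leq r\leq n-1$. Then, with the round metric as base point, the index difference
\[
\pi_k(\R_r(S^n))\otimes\Q\longrightarrow KO_{n+k+1}\otimes \Q\cong\Q
\]
is surjective. In particular, $\pi_k(\R^{\Ric}(S^n))$ contains an element of infinite order.}
\medskip

We draw three consequences. The statement about $\R^{\Ric}$ holds for every spin manifold with a core metric, provided $n\geq12$ and $k\leq n-8$ (Corollary \ref{core}). For odd $n\geq 11$, the space $\R^{\Ric}(S^n)$ has rational cohomology in infinitely many degrees (Corollary \ref{cohomology}). Finally, our elements survive in the observer moduli space (Corollary \ref{moduli}). We do not obtain degrees $k>n-6$, and there the Ricci analogue of \cite{BERW} remains open.

The closest earlier result is the case $k=0$, due to Wraith \cite{Wr} and extended to intermediate Ricci curvature by Reiser and Wraith \cite{RW}. In higher degrees, Hitchin \cite{Hit} and Crowley, Schick and Steimle \cite{CSS} found non-trivial torsion. Botvinnik, Walsh and Wraith \cite{BWW} found rational homotopy in the observer moduli space of Ricci-positive metrics on odd spheres. Their classes come from non-trivial sphere bundles and do not lift to $\R^{\Ric}(S^n)$. Rational classes in $\R^{\Ric}(X)$ itself are known for certain $X$ which have a product of spheres as a connected summand \cite{BEW,FR}, or a non-zero rational Pontryagin class \cite{KKRW,Fr,MS}. These arguments use bundles with fibre $X$ and non-zero $\hat A$-genus, and do not apply to spheres. To our knowledge, no element of infinite order was known in $\pi_k(\R^{\Ric}(S^n))$ for any $n$ and any $k\geq1$.

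The proof passes through the hypersurface $N=S^p\times S^q$ of $S^{p+q+1}$. One can rotate the second factor of $N$ by a function of the first, or the first by a function of the second. Each operation gives an $N$-bundle over a sphere with fibrewise positive curvature. The commutator of the two operations is supported in a disk, and so has finite order by a theorem of Kupers and Randal-Williams. After taking a multiple, the two bundles therefore extend to a bundle over a product of spheres. Its $\hat A$-genus is non-zero, so the metrics do not extend, and the obstruction is an element of $\pi_{k+1}(\R_{r-1}(N))$ with non-zero index (Lemma \ref{product}). We regard this element as a $k$-parameter family of loops. The sphere can be deformed to contain a long neck with cross-section $N$, and we let the cross-section run slowly through these loops. This gives a $k$-parameter family of metrics on the sphere with the same index, up to sign (Theorem \ref{suspension}).

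\section{Background}

Closed manifolds are assumed to be connected, and $ds_m^2$ is the unit round metric on $S^m$. Our curvature conditions are open, so continuous families of metrics over compact manifolds may be taken to be smooth. We regard a curvature tensor $R$ as a quadratic form on bivectors, so that $R(v\wedge w)=\sec(v,w)$ for orthonormal $v,w$. The condition $\Ric_r>0$ is convex in $R$.

A product of round spheres $S^p\times S^q$, with $p,q\geq2$, has $\sec\geq0$. For a unit vector $v$, the vectors $w\perp v$ with $R(v\wedge w)=0$ form a subspace of dimension at most $\max(p,q)$. Hence
\begin{equation}\label{prodcurv}
S^p\times S^q \text{ has } \Ric_{\max(p,q)+1}>0.
\end{equation}

We next recall the relative index of Gromov and Lawson \cite{GL}. Let $W$ be a compact spin manifold of dimension divisible by four, and let $\gamma$ be a psc-metric on $\partial W$. Extend $\gamma$ to a metric on $W$ which is a product near the boundary, and attach a half-infinite cylinder. The Dirac operator is then Fredholm. Its index $\ind(W,\gamma)\in\mathbb Z$ has the following properties.
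\begin{enumerate}
\item[{\bf (i)}] It depends only on $W$ and the path component of $\gamma$ in $\R^+(\partial W)$. If $W$ is closed, it equals $\hat A(W)$.
\item[{\bf (ii)}] Let $W'\subset\operatorname{int}W$ be a compact submanifold of codimension zero. Suppose $W\setminus\operatorname{int}W'$ has a psc-metric which is a product near the boundary, with boundary values $\gamma$ and $\gamma'$. Then $\ind(W,\gamma)=\ind(W',\gamma')$.
\end{enumerate}

Consider a bundle with closed fibres over a compact base, with a smooth family of psc-metrics on the fibres. Choose a horizontal distribution and a metric $g_B$ on the base. By the formulae of O'Neill \cite[Chapter 9]{Be}, the submersion metric with base metric $L^2g_B$ has positive scalar curvature for all large $L$. For a trivial bundle over a product base, with fibre metrics $\gamma_y$, we have more precisely
\begin{equation}\label{adiabatic}
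\scal(L_1^2g_{B_1}+L_2^2g_{B_2}+\gamma_y)=\scal(\gamma_y)+L_1^{-2}e_1+L_2^{-2}e_2,
\end{equation}
where the functions $e_1,e_2$ do not depend on $L_1,L_2$.

Now let $X$ be a closed spin $n$-manifold, and let $k\geq1$ with $n+k+1\equiv0\pmod 4$. For a map $G:S^k\to\R^+(X)$, put
\[
\ind(G)=\ind\big(D^{k+1}\times X,\;L^2ds_k^2+G(x)\big),\qquad L\gg0.
\]
This depends only on the free homotopy class of $G$, and it defines a homomorphism $\pi_k(\R^+(X))\to\mathbb Z$; see \cite{HSS}. Up to a non-zero constant factor, it is Hitchin's index difference \cite{Eb}. The latter is induced by a map $\R^+(X)\to\Omega^{\infty+n+1}KO$. Pulling back a multiple of the Pontryagin character gives a class $\iota_k\in H^k(\R^+(X);\Q)$ with $\langle\iota_k,G_*[S^k]\rangle=\ind(G)$.

Finally, we need one result on the group $\Diff_\partial(D^d)$ of diffeomorphisms of the disk which are the identity near the boundary.

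\begin{Theorem}[{Kupers and Randal-Williams \cite[Theorem A]{KRW}}]\label{disks}
If $d\geq6$ is even, then $\pi_m(B\Diff_\partial(D^d))\otimes\Q=0$ for $m<d-1$.
\end{Theorem}

\section{Some observations about necks}

In this section we convert loops of metrics on a hypersurface into metrics on the ambient manifold. Slowly varying cross-sections are a familiar device in positive Ricci curvature; see Perelman \cite{Per}, Colding and Naber \cite{CN}, and Burdick \cite{Bur}. We need a version for $\Ric_r$ which works in families and keeps track of the index.

Let $N$ be a closed manifold of dimension $d$, and let $1\leq r\leq d-1$. For a metric $dt^2+h_t$ on the product of an interval with $N$, we split each bivector as $\omega=\omega^T+\partial_t\wedge\zeta$, with $\omega^T\in\Lambda^2TN$ and $\zeta\in TN$. Given orthonormal vectors $v,w_1,\dots,w_{r+1}$, we write
\[
\omega_\nu=v\wedge w_\nu=\omega_\nu^T+\partial_t\wedge\zeta_\nu .
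\]

\begin{Lemma}\label{algebra}
Let $c>0$. Suppose that all the sums defining $\Ric_r$ for a slice metric $h=h_t$ are at least $(r+1)c$. Then on that slice
\[
\sum_{\nu=1}^{r+1}R^h(\omega_\nu^T)\geq c\sum_{\nu=1}^{r+1}|\omega_\nu^T|^2 .
\]
\end{Lemma}

\begin{proof}
Write $v=\cos\theta\,e+\sin\theta\,\partial_t$, where $e\in TN$ is a unit vector. Neither side changes if we choose another orthonormal basis for the span of the $w_\nu$. We may therefore assume that $w_1,\dots,w_r$ are perpendicular to $e$ and $\partial_t$. Let $w$ be the component of $w_{r+1}$ perpendicular to $e$ and $\partial_t$. Then $w\perp w_1,\dots,w_r$, and the left side is
\[
\cos^2\theta\,\Big(\sum_{\nu=1}^r\sec^h(e,w_\nu)+R^h(e\wedge w)\Big).
\]
As $|w|\leq1$, the bracket is a convex combination of a $\Ric_r$-sum and, if $w\neq0$, a $\Ric_{r+1}$-sum. The latter is $(r+1)/r$ times an average of $\Ric_r$-sums. So the bracket is at least $(r+1)c$. On the other hand, $|\omega_\nu^T|^2\leq\cos^2\theta$ for each $\nu$.
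\end{proof}

\begin{Definition}
A metric $g$ on a closed $(d+1)$-manifold $X$ has {\em equator} $(N,h)$ if $(X,g)$ contains an isometric copy of $\big([-t_0,0]\times N,\ dt^2+\rho(t)^2h\big)$, for some $t_0>0$ and some positive function $\rho$ with $\rho'(0)=0$.
\end{Definition}

For example, a metric containing a round hemisphere has equator $(S^d,ds_d^2)$. Our first observation is that a long neck can be grown next to an equator.

\begin{Lemma}\label{stretch}
Suppose $g\in\R_{r+1}(X)$ has equator $(N,h)$, with $h\in\R_r(N)$. Let $\Lambda>1$. For all sufficiently small $\delta>0$, the path component of $g$ in $\R_{r+1}(X)$ contains a metric with a region isometric to
\begin{equation}\label{neck}
\big([1,\Lambda]\times N,\ \delta^{-2}d\tau^2+\tau h\big).
\end{equation}
\end{Lemma}

\begin{proof}
Choose $c$ for $h$ as in Lemma \ref{algebra}. For any warped product $dt^2+\rho^2h$, that lemma gives
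\[
\sum_\nu R(\omega_\nu)\geq\frac{c-\rho'^2}{\rho^2}\sum_\nu|\omega^T_\nu|^2-\frac{\rho''}{\rho}\sum_\nu|\zeta_\nu|^2 .
\]
So such a metric has $\Ric_{r+1}>0$ wherever $\rho''<0$ and $\rho'^2<c$.

The warping function of $g$ satisfies $\rho''<0$, because $\Ric(\partial_t,\partial_t)>0$. We may thus use the slope $m=\rho'$ as a coordinate. Write $\log\rho=\phi(m)$, so that $\phi'(m)=m/(\rho\rho'')$. For $m>0$ the metric becomes
\begin{equation}\label{slope}
e^{2\phi}\Big(\frac{\phi'(m)^2}{m^2}\,dm^2+h\Big).
\end{equation}
Conversely, let $\phi$ be any function of $m>0$ with $\phi'<0$. Put $dt=e^\phi\phi'\,dm/m$ and $\rho=e^\phi$. Then \eqref{slope} is a warped product with $\rho'=m$ and $\rho''=m/(e^\phi\phi')<0$.

For the function $\phi$ coming from $g$, we have $\phi'(m)\to0$ as $m\to0$. Choose a small $m_1>0$ such that $m_1^2<c$ and $\phi'>-1/m$ on $(0,m_1]$. Let $\delta<2m_1$. Choose a cut-off function $\chi\geq0$, compactly supported in $(0,m_1)$ and equal to $1$ on $J=[\delta/(2\sqrt\Lambda),\delta/2]$. Let $\psi$ be a primitive of $-\chi\cdot(\phi'+1/m)$, so that $\psi'\leq0$.

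Now replace $\phi$ in \eqref{slope} by $\phi+\sigma\psi$, for $\sigma\in[0,1]$. On each side of the support of $\chi$, this multiplies the metric by a constant. The slices separate $X$, since they are two-sided and $\pi_1(X)$ is finite. We may therefore rescale the two remaining parts of $X$ by these constants. The result is a path in $\R_{r+1}(X)$ starting at $g$.

At $\sigma=1$, the function $\phi+\psi+\log m$ is constant on $J$. The substitution $m=\delta/(2\sqrt\tau)$ then turns the metric on $J\times N$ into a constant multiple of \eqref{neck}. A final rescaling completes the proof.
\end{proof}

The next result is the main geometric step. A counterpart of the index statement, for psc-metrics, appears in \cite[Section 3.6]{BERW}. We write $\Sigma$ for reduced suspension.

\begin{Theorem}\label{suspension}
Let $X$ be a closed spin manifold of dimension $n=d+1$. Suppose $g\in\R_{r+1}(X)$ has equator $(N,h)$, with $h\in\R_r(N)$. Let $P$ be a closed manifold with a base point, and let $F:\Sigma P\to\R_r(N)$ be a map based at $h$. Then there is a map $G$, from $P$ to the path component of $g$ in $\R_{r+1}(X)$, such that
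\[
\ind(G\circ f)=\pm\ind(F\circ\Sigma f)
\]
for every smooth based map $f:S^k\to P$ with $k\geq1$ and $n+k+1\equiv0\pmod4$.
\end{Theorem}

\begin{proof}
Represent $F$ by a smooth family $h_{x,s}$, with $x\in P$ and $s\in[0,1]$. We may assume that $h_{x,s}=h$ when $x$ is the base point, and when $s$ is near $0$ or $1$.

\medskip\noindent{\bf Stage 1: The metrics.}
For $\epsilon,\delta\in(0,1)$, put $\Lambda=e^{1/\epsilon}$ and consider on $[1,\Lambda]\times N$ the metrics
\begin{equation}\label{family}
\delta^{-2}d\tau^2+\gamma_{x,\tau},\qquad\text{where }\ \gamma_{x,\tau}=\tau\,h_{x,\epsilon\log\tau}.
\end{equation}
Below, $c$ and $C$ denote positive constants depending only on the family $h_{x,s}$. Let $t=\tau/\delta$ and $S=h_{x,s}^{-1}\partial_sh_{x,s}$. The shape operator of a slice is
\[
A=\frac{\delta}{2\tau}(I+\epsilon S).
\]
With norms and covariant derivatives taken in the slice metric $\gamma_{x,\tau}$, we get
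\[
|A|\leq\frac{C\delta}{\tau},\qquad
|\nabla A|\leq\frac{C\epsilon\delta}{\tau^{3/2}},\qquad
\Big|\partial_tA+A^2+\frac{\delta^2}{4\tau^2}I\Big|\leq\frac{C\epsilon\delta^2}{\tau^2}.
\]
The Gauss, Codazzi and radial curvature equations now give
\[
R(\omega)\geq R^{\gamma_{x,\tau}}(\omega^T)-\frac{C\delta^2}{\tau^2}|\omega^T|^2-\frac{C\epsilon\delta}{\tau^{3/2}}|\omega^T||\zeta|+\Big(\frac14-C\epsilon\Big)\frac{\delta^2}{\tau^2}|\zeta|^2 .
\]
Given orthonormal $v,w_1,\dots,w_{r+1}$, define $U,V\geq0$ by
\[
U^2=\tau^{-1}\sum_\nu|\omega_\nu^T|^2,\qquad V^2=\delta^2\tau^{-2}\sum_\nu|\zeta_\nu|^2 .
\]
These are not both zero. By compactness, Lemma \ref{algebra} applies to $\gamma_{x,\tau}$ with constant $c/\tau$. Using $\tau\geq1$ and the Cauchy--Schwarz inequality, we obtain
\[
\sum_\nu R(\omega_\nu)\geq(c-C\delta^2)U^2-C\epsilon\,UV+\big(\tfrac14-C\epsilon\big)V^2 .
\]
This is positive for all sufficiently small $\epsilon$ and $\delta$.

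Fix such an $\epsilon$, and hence $\Lambda$. For small $\delta$, apply Lemma \ref{stretch} and replace the neck \eqref{neck} by \eqref{family}. The two agree near $\tau=1$ and $\tau=\Lambda$, so this defines $G(x)\in\R_{r+1}(X)$. At the base point they agree everywhere, so $G$ maps into the path component of $g$.

\medskip\noindent{\bf Stage 2: Product collars.}
From now on we need only preserve positive scalar curvature. Let $I_0,I_1$ be disjoint intervals at the two ends of $[1,\Lambda]$ on which $\gamma_{x,\tau}=\tau h$. Pick interior points $\tau_0\in I_0$ and $\tau_1\in I_1$. Choose a smooth self-map $\theta$ of $[1,\Lambda]$ which preserves $I_0$ and $I_1$, is the identity outside a compact subset of their interiors, and takes the constant value $\tau_i$ near $\tau_i$.

By \eqref{adiabatic}, if $\delta$ was chosen small enough, the linear homotopy from the identity to $\theta$ deforms \eqref{family} through psc-metrics to $\delta^{-2}d\tau^2+\gamma_{x,\theta(\tau)}$. We then have a decomposition
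\[
X=X_0\cup\big([\tau_0,\tau_1]\times N\big)\cup X_1 .
\]
The metrics are products near the two cuts, and on $X_i$ they equal a psc-metric $g_i$ which does not depend on $x$. Again by \eqref{adiabatic}, we may lengthen the middle piece, replacing $\delta^{-2}$ by $L^2$ for any $L\geq\delta^{-1}$. The resulting family $G^L$ is homotopic to $G$ in $\R^+(X)$.

\medskip\noindent{\bf Stage 3: The index.}
Pulling back along $f$, we may assume $P=S^k$. Let $Q=[\tau_0,\tau_1]\times D^{k+1}$. Define a map $\partial Q\to\R^+(N)$ by $\gamma_{x,\theta(\tau)}$ on $[\tau_0,\tau_1]\times S^k$ and by $\tau_ih$ on $\{\tau_i\}\times D^{k+1}$. After division by $\theta(\tau)$, this is the composite of $F$ with a map $\partial Q\to S^{k+1}$ of degree $\pm1$.

Let $Q^\circ$ be the complement of the interior of a small ball $D^{k+2}\subset\operatorname{int}Q$. Since $Q^\circ$ deformation retracts to $\partial Q$, our map extends to a family of psc-metrics $\gamma_y$, $y\in Q^\circ$. We take it to be constant in the normal direction near each boundary face. Its restriction $F'$ to $\partial D^{k+2}$ satisfies $\ind(F')=\pm\ind(F)$.

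Choose a metric $g_D$ on $D^{k+1}$ which is a unit round cylinder near the boundary. Choose a metric $g_Q$ on $Q^\circ$ which equals $d\tau^2+g_D$ near $\partial Q$ and is a unit round cylinder near $\partial D^{k+2}$. For large $L$, the metrics
\[
L^2g_Q+\gamma_y\ \text{ on }Q^\circ\times N,\qquad L^2g_D+g_i\ \text{ on }D^{k+1}\times X_i
\]
have positive scalar curvature. They fit together to give a psc-metric on
\[
(D^{k+1}\times X)\setminus\operatorname{int}(D^{k+2}\times N)
\]
which is a product near the boundary. Its boundary values are $L^2ds_k^2+G^L(x)$ and $L^2ds_{k+1}^2+F'(y)$. By \eqref{adiabatic}, for large $L$ the first of these stays psc when the coefficient of $ds_k^2$ is increased further. Properties (i) and (ii) of the index now give $\ind(G)=\ind(G^L)=\pm\ind(F')$.
\end{proof}

Our last observation is that a product of spheres can serve as an equator of the sphere.

\begin{Lemma}\label{clifford}
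Let $p,q\geq2$. The path component of the round metric in $\R_{\max(p,q)+2}(S^{p+q+1})$ contains a metric with equator $(S^p\times S^q,\,ds_p^2+ds_q^2)$.
\end{Lemma}

\begin{proof}
We use metrics $dt^2+f(t)^2ds_p^2+f(-t)^2ds_q^2$, with $t\in[-\pi/2,\pi/2]$. Put
\[
f_0(t)=\begin{cases}\cos t,&t\leq0,\\1,&t\geq0,\end{cases}\qquad
f_1(t)=2\sin\Big(\frac t2+\frac\pi4\Big),\qquad f_\sigma=(1-\sigma)f_0+\sigma f_1 .
\]
Each $f_\sigma$, $\sigma\in[0,1]$, defines a $C^1$ metric on $S^{p+q+1}$ which is smooth on each of the closed halves $t\leq0$ and $t\geq0$. The metric defined by $f_1$ is round.

Write $a(t)=f_\sigma(t)$ and $b(t)=f_\sigma(-t)$. The curvature operator is diagonal in the usual frame, with entries
\[
-\frac{a''}a,\qquad-\frac{b''}b,\qquad\frac{1-a'^2}{a^2},\qquad\frac{1-b'^2}{b^2},\qquad-\frac{a'b'}{ab}.
\]
All five are non-negative. On $t\leq0$, the first, third and fourth have a positive lower bound. So on this half the curvature is bounded below by a positive multiple of that of $S^{p+1}\times S^q$. On $t\geq0$ the same holds with $S^p\times S^{q+1}$. By \eqref{prodcurv}, both closed halves have $\Ric_{\max(p,q)+2}>0$.

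It remains to smooth these metrics at $t=0$. Let $T_\sigma$ be the average of the two one-sided quadratic Taylor polynomials of $f_\sigma$ at $0$. For small $\mu>0$, choose an even function $\chi$ with values in $[0,1]$, equal to $1$ near $0$, supported in $[-\mu,\mu]$, and with $|t\chi'|,|t^2\chi''|\leq\mu$. A slowly varying function of $\log|t|$ will do. Then
\[
\tilde f_\sigma=f_\sigma+\chi\cdot(T_\sigma-f_\sigma)
\]
is smooth. We have $T_\sigma-f_\sigma=O(t^2)$ and $T_\sigma'-f_\sigma'=O(t)$. Hence on $[-\mu,\mu]$, the $1$-jet of $\tilde f_\sigma$ is within $O(\mu)$ of the $1$-jet of $f_\sigma$ at $0$, and
\[
\tilde f_\sigma''=(1-\chi)f_\sigma''+\chi T_\sigma''+O(\mu).
\]
So the curvature tensor there is within $O(\mu)$ of a convex combination of the two one-sided curvature tensors at $t=0$, uniformly in $\sigma$.

For small $\mu$, the functions $\tilde f_\sigma$ therefore give a path in $\R_{\max(p,q)+2}(S^{p+q+1})$. The function $\tilde f_1$ is $C^2$-close to $f_1$, so a linear homotopy continues this path to a round metric. Near $t=0$ we have $\tilde f_0(t)=\tilde f_0(-t)=1-t^2/4$, which gives the required equator.
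\end{proof}

\section{Families of metrics on a product of spheres}

Throughout this section, $N=S^p\times S^q$ and $d=p+q$ is even. We assume given positive integers $i,j$ with
\begin{equation}\label{range}
2j+1\leq p\leq4i-1,\qquad 2i+1\leq q\leq4j-1 .
\end{equation}
In particular, $p,q\geq3$. Put
\[
a=4i-1-p,\qquad b=4j-1-q,\qquad \ell=i+j,\qquad k=a+b=4\ell-d-2,
\]
and assume $k\geq1$. By \eqref{range} we have $d\geq2\ell+2$, and so $k\leq d-6$.

We identify $S^m$ with $\mathbb R^m\cup\{\infty\}$, on which $SO(m)$ acts fixing $\infty$. As $q\geq2i+1$, there is an oriented vector bundle of rank $q$ over $S^{4i}$ with non-zero rational Pontryagin class $p_i$. Its clutching function is a map $S^a\wedge S^p\to SO(q)$. We represent it by smooth maps $\alpha_z:S^p\to SO(q)$, $z\in S^a$, with $\alpha_z(x)=1$ when $|x|\geq1$ or $z$ is the base point. In the same way, a bundle of rank $p$ over $S^{4j}$ with $p_j\neq0$ gives maps $\beta_{z'}:S^q\to SO(p)$, $z'\in S^b$. Define diffeomorphisms of $N$ by
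\[
\Phi_z(x,y)=(x,\alpha_z(x)y),\qquad\Psi_{z'}(x,y)=(\beta_{z'}(y)x,y).
\]
They lie in the group $\mathcal D$ of diffeomorphisms which fix pointwise both the wedge $(S^p\times\infty)\cup(\infty\times S^q)$ and the set $\{|x|\geq2,\ |y|\geq2\}$.

Let $E_\alpha\to S^{a+1}$ and $E_\beta\to S^{b+1}$ be the $N$-bundles with clutching functions $\Phi$ and $\Psi$. Note that $E_\alpha$ is the sphere bundle $S(\xi\oplus\mathbb R)$ over $S^{a+1}\times S^p$, where $\xi$ is the pullback of our rank $q$ bundle along a map of degree one to $S^{4i}$. There is a similar description of $E_\beta$.

The commutator in the next proof is the Milnor pairing \cite{Mil,ABK}. The comparison of the $\hat A$-genus with the signature follows \cite{HSS,KKRW}. Bundles with non-zero $\hat A$-genus whose base and fibre are products of two spheres were constructed by Frenck and Reinhold \cite{FR}. What matters for us is that the restriction to each factor of the base is of the linear form above.

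\begin{Lemma}\label{bundle}
For suitable $\alpha$ and $\beta$, the bundle $E_\alpha\cup E_\beta$ over $S^{a+1}\vee S^{b+1}$ extends to a smooth $N$-bundle $E$ over $B=S^{a+1}\times S^{b+1}$ such that $E$ is spin and $\hat A(E)\neq0$.
\end{Lemma}

\begin{proof}
Both $\Phi_z$ and $\Psi_{z'}$ preserve $|x|$ and $|y|$. The first is the identity where $|x|\geq1$, and the second where $|y|\geq1$. Their commutator is therefore supported in $\{|x|\leq1,\ |y|\leq1\}$. This set lies in the interior of the disk $D^d$ of radius $2$ in $\mathbb R^p\times\mathbb R^q$. So the Samelson product of $\Phi$ and $\Psi$ factors as
\[
S^k=S^a\wedge S^b\longrightarrow\Diff_\partial(D^d)\subset\mathcal D .
\]
Since $k+1\leq d-5$, it has finite order by Theorem \ref{disks}. At least one of $a,b$ is positive. We precompose the corresponding family, $\alpha$ or $\beta$, with a self-map of its parameter sphere whose degree is this order. This kills the Samelson product and keeps the Pontryagin class non-zero.

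The Samelson product is adjoint, up to sign, to the Whitehead product of the two classifying maps into $B\mathcal D$. The latter is the obstruction to extending over the top cell of $B$. So an extension $E$ with structure group $\mathcal D$ exists, and we take it to be smooth. Its dimension is $k+2+d=4\ell$.

The point $(\infty,\infty)$ defines a section of $E$ along which $TE$ is stably trivial. As $N$ is $2$-connected, restriction to this section is an isomorphism on cohomology in degrees at most two. Hence $E$ is spin.

We now use rational cohomology. Let $u$ and $v$ be the pullbacks of generators of $H^{a+1}(S^{a+1})$ and $H^{b+1}(S^{b+1})$. The bundle $E$ contains $B\times(S^p\vee S^q)$, and the cohomology of this pair vanishes below degree $d$. So the generators of $H^p(S^p)$ and $H^q(S^q)$ extend to classes $e$ and $e'$ on $E$. By the Leray--Hirsch theorem, $H^*(E)$ is free over $H^*(B)$ on $1,e,e',ee'$. The ideal generated by $u$ has square zero and half the dimension of $H^*(E)$. It is thus its own annihilator under the Poincar\'e pairing, and so $E$ has signature zero.

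The tangent bundle of $E_\alpha$ is stably the pullback of $\xi$. Its total Pontryagin class is therefore $1+\lambda ue$, with $\lambda\neq0$. Likewise, that of $E_\beta$ is $1+\mu ve'$, with $\mu\neq0$. Both submanifolds have trivial normal bundle in $E$, and a class vanishing on both is a multiple of $uv$. Hence
\[
\log p(E)=\lambda ue+\mu ve'+uv\,\eta
\]
for some class $\eta$. Let $t_m$ be the component of $\log p(E)$ in degree $4m$. For a multiplicative sequence $K$, we have $K(p(E))=\exp(\sum_m\kappa_mt_m)$, where $\kappa_m$ is the coefficient of $p_m$ in $K_m$. Since $u^2=v^2=0$, it follows that
\[
K[E]=\kappa_\ell\,T+\kappa_i\kappa_j\,Z,\qquad\text{where }\ T=t_\ell[E],\quad Z=\lambda\mu\,(ue\cdot ve')[E]\neq0 .
\]
For the $L$-sequence and the $\hat A$-sequence, the coefficients are \cite[\S1]{Hir}
\[
l_m=\frac{2^{2m}(2^{2m-1}-1)|B_{2m}|}{(2m)!}>0,\qquad \hat a_m=-\frac{|B_{2m}|}{2(2m)!}<0,
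\]
where the $B_{2m}$ are Bernoulli numbers. The signature theorem gives $T=-l_il_jZ/l_\ell$. Therefore
\[
\hat A(E)=\Big(\hat a_i\hat a_j-\hat a_\ell\,\frac{l_il_j}{l_\ell}\Big)Z,
\]
and the bracket is positive.
\end{proof}

We next put metrics on the fibres of $E_\alpha$ and $E_\beta$. The method of shrinking fibres is classical for Ricci curvature \cite[9.70]{Be}, and is due to Reiser and Wraith \cite{RW} for $\Ric_r$. A similar use of it, for single diffeomorphisms of $S^3\times S^3$, occurs in \cite{BNS}.

\begin{Lemma}\label{product}
Let $r=\max(p,q)+1$. There is a map $F:S^{k+1}\to\R_r(N)$, based at $h=ds_p^2+ds_q^2$, with $\ind(F)\neq0$.
\end{Lemma}

\begin{proof}
Choose a metric connection on $\xi$ which is trivial on the copy of $S^p$ over the base point of $S^{a+1}$. Each fibre of $E_\alpha$ is a linear $S^q$-bundle over $S^p$. Give it the connection metric with base $ds_p^2$ and fibres $\epsilon^2ds_q^2$. We check that these metrics lie in $\R_r$ for small $\epsilon$.

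Such a metric is that of the $\epsilon$-sphere bundle in a vector bundle over $S^p$, equipped with its connection metric. Let $\omega$ be a unit decomposable bivector, and let $\omega^H$ and $\omega^V$ be its purely horizontal and purely vertical parts. Along the zero section, the sectional curvature of the vector bundle is $|\omega^H|^2+O(|\omega^H||\omega^V|)$, where the second term comes from the curvature of the connection. The shape operator of the $\epsilon$-sphere bundle is $\epsilon^{-1}$ on vertical vectors and zero on horizontal ones. By the Gauss equation, its sectional curvature satisfies
\[
R(\omega)\geq|\omega^H|^2+\epsilon^{-2}|\omega^V|^2-C|\omega^V|-C\epsilon\geq|\omega^H|^2+|\omega^V|^2-C'\epsilon
\]
for small $\epsilon$, with constants uniform over $S^{a+1}$. As $|\omega^H|^2+|\omega^V|^2$ is the sectional curvature of $S^p\times S^q$, the claim follows from \eqref{prodcurv}.

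We treat $E_\beta$ in the same way. Over the base point, the two families take the values $ds_p^2+\epsilon^2ds_q^2$ and $\epsilon^2ds_p^2+ds_q^2$. Both are joined to $h$ through products of round metrics.

Let $E\to B$ be as in Lemma \ref{bundle}, and consider the associated bundle with fibre $\R_r(N)$. We have shown that it has a section over $S^{a+1}\vee S^{b+1}$ with value $h$ at the base point. Let $D^{k+2}$ be a small disk in the top cell of $B$. The section extends over $B^\circ=B\setminus\operatorname{int}D^{k+2}$, which deformation retracts to the wedge. Trivialise $E$ over the disk, using a path to the base point. The restriction of the section to $\partial D^{k+2}$ is then a map $F:S^{k+1}\to\R_r(N)$ into the path component of $h$.

We may take the section to be constant in the normal direction near $\partial B^\circ$. Choose a horizontal distribution which is trivial there, and a metric on $B^\circ$ which is a round cylinder there. Scaling up the base gives a psc-metric on $E|_{B^\circ}$ which is a product near the boundary, with boundary value $L^2ds_{k+1}^2+F(y)$. By properties (i) and (ii) of the index,
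\[
\ind(F)=\pm\hat A(E)\neq0 .
\]
A free homotopy makes $F$ a based map.
\end{proof}

\section{The Main Theorem}

It remains to choose the dimensions.

\begin{Theorem}\label{main}
Let $n\geq11$ and $1\leq k\leq n-6$, with $n+k+1\equiv0\pmod4$. Let $\lfloor n/2\rfloor+3\leq r\leq n-1$. Then the homomorphism $\ind:\pi_k(\R_r(S^n),ds_n^2)\to\mathbb Z$ is non-zero.
\end{Theorem}

\begin{proof}
Suppose first that $n$ is odd. Put $d=n-1$ and $\ell=(n+k+1)/4$. Then $k$ is even, so $2\leq k\leq d-6$. It follows that $\ell\geq4$ and
\[
\ell+1\leq d/2\leq2\ell-2 .
\]
If $\ell$ is even, take $i=j=\ell/2$ and $p=q=d/2$. Then \eqref{range} holds. If $\ell$ is odd, take $i=(\ell-1)/2$ and $j=(\ell+1)/2$. In this case \eqref{range} reads
\[
\ell+2\leq p\leq2\ell-3,\qquad\ell\leq q\leq2\ell+1 .
\]
The first interval is non-empty, since $\ell\geq5$. Let $p$ be its point nearest to $d/2$, and let $q=d-p$. Then $|p-d/2|\leq1$, and so $q$ lies in the second interval. In both cases, $\max(p,q)\leq d/2+1$.

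Lemma \ref{product} gives a based map $S^{k+1}\to\R_{d/2+2}(S^p\times S^q)$ with non-zero index. Lemma \ref{clifford} gives a metric with equator $(S^p\times S^q,\,ds_p^2+ds_q^2)$ in the round component of $\R_{d/2+3}(S^n)$. Theorem \ref{suspension}, with $P=S^k$, now gives a map from $S^k$ to this component with non-zero index. As $d/2+3=\lfloor n/2\rfloor+3$, this proves the theorem for odd $n$.

Now let $n$ be even. Then $k$ is odd, and the congruence excludes $k=n-7$. So $k\leq n-9$, and the case just proved applies to the pair $(n-1,k+1)$. It gives an element of $\pi_{k+1}(\R_{n/2+2}(S^{n-1}),ds_{n-1}^2)$ with non-zero index. The round metric on $S^n$ has equator $(S^{n-1},ds_{n-1}^2)$. A second application of Theorem \ref{suspension} gives the required element of $\pi_k(\R_{n/2+3}(S^n),ds_n^2)$.
\end{proof}

A {\em core metric} is a Ricci-positive metric which contains an isometrically embedded round hemisphere of full dimension. The notion is due to Burdick \cite{Bur}, and we use the formulation in \cite{RT}. Examples of manifolds with core metrics are the complex projective spaces and the products $S^p\times S^q$ with $p,q\geq2$; see \cite{RT} for a longer list.

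\begin{Corollary}\label{core}
Let $X$ be a closed spin manifold of dimension $n\geq12$ with a core metric $g$. If $1\leq k\leq n-8$ and $n+k+1\equiv0\pmod4$, then $\pi_k(\R^{\Ric}(X),g)$ contains an element with non-zero index, and hence of infinite order.
\end{Corollary}

\begin{proof}
Theorem \ref{main} gives an element of $\pi_{k+1}(\R_{n-2}(S^{n-1}),ds_{n-1}^2)$ with non-zero index. The metric $g$ has equator $(S^{n-1},ds_{n-1}^2)$, so Theorem \ref{suspension} applies.
\end{proof}

\begin{Corollary}\label{cohomology}
Let $n,k,r$ be as in Theorem \ref{main}, with $n$ odd. Then every power of $\iota_k$ is non-zero on the round component of $\R_r(S^n)$. In particular, for each odd $n\geq11$, the group $H^m(\R^{\Ric}(S^n);\Q)$ is non-zero for infinitely many $m$.
\end{Corollary}

\begin{proof}
Regard the map from Lemma \ref{product}, with $p,q$ as in the proof of Theorem \ref{main}, as a family of loops parameterised by $S^k$. Concatenating $m$ such loops gives a family of loops parameterised by $P=(S^k)^m$. Theorem \ref{suspension} turns this into a map $G:P\to\R_r(S^n)$ which has non-zero index on each factor. Thus $G^*\iota_k=c_1u_1+\dots+c_mu_m$, where the $u_\nu$ are the standard generators of $H^k(P;\Q)$ and every $c_\nu$ is non-zero. As $k$ is even,
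\[
G^*\iota_k^m=m!\,c_1\cdots c_m\,u_1\cdots u_m\neq0 .
\]
For the last statement, note that one of $k=2$ and $k=4$ is allowed for each odd $n\geq11$.
\end{proof}

Finally, let $\Diff_{x_0}(S^n)$ be the group of diffeomorphisms which fix a point $x_0$ and have derivative the identity there. It acts freely on $\R_r(S^n)$. The quotient is the {\em observer moduli space}, and the quotient map is a principal bundle; see \cite{BWW}.

\begin{Corollary}\label{moduli}
For $n,k,r$ as in Theorem \ref{main}, the group $\pi_k\big(\R_r(S^n)/\Diff_{x_0}(S^n)\big)$, based at the round metric, contains an element of infinite order.
\end{Corollary}

\begin{proof}
By the long exact sequence of the bundle, it is enough to show that $\ind$ vanishes on the image of $\pi_k(\Diff_{x_0}(S^n))$. By property (ii), the index of such a class is $\pm\hat A(E)$, where $E$ is the corresponding $S^n$-bundle over $S^{k+1}$.

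The rational cohomology of $E$ lies in the degrees $0$, $k+1$, $n$ and $n+k+1$. As $k+1<n$, the signature of $E$ is zero. A Pontryagin class of degree $n$ vanishes, since it is detected on the fibre. One of degree $k+1$ has square zero, since it comes from the base. So the only Pontryagin number which can be non-zero is that of the top class. It vanishes by the signature theorem, and hence $\hat A(E)=0$.
\end{proof}

\end{document}
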